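\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\title[Volume-preserving flat flows converge to Wulff shapes]{Implicit time discretization for the volume-preserving mean curvature flow: convergence to Wulff shapes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Almgren--Taylor--Wang scheme for the volume-preserving mean curvature flow in any dimension. Surface tension and mobility are given by arbitrary norms, crystalline ones included. We prove that every flat flow starting from a bounded set of finite perimeter approaches a finite union of equal, non-overlapping Wulff shapes, whose centers may depend on time. The energies of the scheme converge to the sum of the perimeters of these shapes. In the Euclidean case the convergence is exponential, to a fixed union of balls, unless balls become asymptotically tangent. The proof combines outward minimality with a one-sided estimate in time for the distance function. It requires neither a monotonicity formula nor the convergence of the perimeters.
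\end{abstract}

\maketitle

\section{Introduction}

The minimizing movements scheme of Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS} produces discrete evolutions $E_h(t)$ whose limits $E(t)$ continue mean curvature flow past its singularities. Its basic difficulty is that boundary may be hidden in the limit $h\downarrow0$. For this reason the limit was identified in \cite{LS} only under the hypothesis
\begin{equation}\label{LS}
\int_0^T P(E_h(t))\,dt\longrightarrow\int_0^T P(E(t))\,dt .
\end{equation}
De Philippis and Laux \cite{DL} verified \eqref{LS} for mean convex initial sets, using that the scheme preserves outward minimality. Without \eqref{LS}, De Gennaro and Stuvard \cite{DS} recently showed that for $n\le7$ the varifold limits are Brakke flows.

\medskip

Much less is known when the volume is constrained. The motion law becomes $V=\lambda(t)-H$, the comparison principle is lost, and mean convexity is not preserved. The counterpart of \cite{LS}, due to Mugnai--Seis--Spadaro \cite{MSS}, is again conditional on \eqref{LS}. On the other hand, this flow exists forever. It is the gradient flow of the isoperimetric problem, and the central question is where it goes. We answer this question without assuming \eqref{LS}, and in the anisotropic setting for which the scheme was designed in \cite{ATW}.

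\medskip

Let $n\ge2$ and let $\phi,\psi$ be norms on $\R^n$. We write $\phi^\circ$ for the dual norm of $\phi$ and $W=\{\phi^\circ\le1\}$ for the Wulff shape, and we set
\[
P(E)=\int_{\partial^*E}\phi(\nu)\,d\Ha^{n-1},\qquad sd_E=\dist_\psi(\cdot,E)-\dist_\psi(\cdot,\R^n\setminus E).
\]
Let $E_0$ be a bounded set of finite perimeter with volume $m>0$. Following \cite{MSS}, for $h>0$ we choose successively
\begin{equation}\label{MM}
E_k\in\arg\min_E\Big\{P(E)+\frac1h\int_E sd_{E_{k-1}}+\frac1{\sqrt h}\big||E|-m\big|\Big\}.
\end{equation}
The energies $\En_k=P(E_k)+h^{-1/2}\big||E_k|-m\big|$ are non-increasing in $k$. We put $E_h(t)=E_k$ and $\En_h(t)=\En_k$ for $t\in[kh,(k+1)h)$.

\begin{defn}
A family $(E(t))_{t\ge0}$ is a \emph{volume-preserving flat flow} if, for some sequence $h_j\downarrow0$, we have $E_{h_j}(t)\to E(t)$ in $L^1$ for every $t$. After passing to a subsequence, we always assume that $\En(t)=\lim_j\En_{h_j}(t)$ exists for every $t$.
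\end{defn}

Such flows exist, see \cite{MSS} and Remark \ref{rem exist}. Convex sets converge to a ball by Huisken \cite{Hu}, and to a Wulff shape by Andrews \cite{An} for smooth anisotropies and by Bellettini--Caselles--Chambolle--Novaga \cite{BCCN} for crystalline ones. For fixed $h$, the Euclidean discrete flow was analyzed by Morini--Ponsiglione--Spadaro \cite{MPS}. For flat flows starting from general sets, the reference result is the following.

\begin{thm}[Julin--Niinikoski \cite{JN}]\label{thm JN}
Let $n\le3$, let $\phi$ and $\psi$ be the Euclidean norm, and let $E_0$ be open. As $t\to\infty$, every volume-preserving flat flow approaches a finite union of disjoint equal balls, whose centers may depend on time.
\end{thm}

Exponential convergence was then obtained in the plane \cite{JMPS} and, when the balls stay apart, in $\R^3$ \cite{JMOS}. Smooth anisotropies in the plane are treated in \cite{KK}, and eventual regularity for $n\le3$ in \cite{AJJ}. To our knowledge, the question has remained open for the Euclidean perimeter when $n\ge4$, and for general anisotropies when $n\ge3$.

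Our main theorem removes the restrictions on both the dimension and the anisotropy.

\begin{thm}\label{thm main}
Let $n\ge2$, let $\phi,\psi$ be arbitrary norms, and let $E(t)$ be a volume-preserving flat flow. Then there are an integer $N\ge1$ and a radius $R>0$ with $N|RW|=m$ and the following property. For every $\eps\in(0,R)$ and all sufficiently large $t$ there are points $x_1(t),\dots,x_N(t)$ such that, up to null sets,
\begin{equation}\label{close}
\bigcup_{i=1}^N\big(x_i(t)+(R-\eps)W\big)\subset E(t)\subset\bigcup_{i=1}^N\big(x_i(t)+(R+\eps)W\big),
\end{equation}
and the union on the left is disjoint. Moreover,
\begin{equation}\label{energy limit}
\lim_{t\to\infty}\lim_{j\to\infty}P(E_{h_j}(t))=N\,P(RW).
\end{equation}
\end{thm}

By \eqref{energy limit}, $N=1$ whenever $P(E_0)$ is less than $2^{1/n}$ times the perimeter of the Wulff shape of volume $m$. The theorem also shows that the defect in \eqref{LS} disappears for large times, provided the Wulff shapes cannot share a facet.

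\begin{cor}\label{cor hidden}
If $W$ is strictly convex, or if $N=1$, then
\[
\lim_{t\to\infty}\Big(\lim_{j\to\infty}P(E_{h_j}(t))-P(E(t))\Big)=0 .
\]
\end{cor}

In the Euclidean case we extend exponential convergence to every dimension. In the next statement the centers are chosen so that \eqref{close} holds with $\eps=\eps(t)\to0$.

\begin{thm}\label{thm exp}
Let $n\ge2$ and let $\phi$ and $\psi$ be the Euclidean norm. Assume that $N=1$ or that $\limsup_{t\to\infty}\min_{i\ne l}|x_i(t)-x_l(t)|>2R$. Then there are a fixed union $F$ of $N$ disjoint balls of radius $R$ and constants $c,C>0$ such that
\[
|E(t)\Delta F|+|\En(t)-P(E(t))|\le Ce^{-ct}\qquad\text{for all }t\ge0 .
\]
\end{thm}

We do not prove that the centers converge in the remaining cases, nor that \eqref{LS} holds on finite time intervals. The time-independent part of our argument gives an Alexandrov theorem for arbitrary norms.

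\begin{cor}\label{cor alex}
Let $E$ be a bounded set of finite perimeter and positive volume such that $P(F)\ge P(E)-o(|F\Delta E|)$ among sets with $|F|=|E|$. Then $E$ is, up to a null set, a finite union of equal Wulff shapes with disjoint interiors.
\end{cor}

This notion of criticality is stronger than criticality under diffeomorphisms. For the latter we refer to \cite{DM} in the Euclidean case and to \cite{DKS} for smooth elliptic norms. A crystalline result for limits of almost critical sets of smooth energies is in \cite{DMMN}.

\medskip

As in \cite{DM,JN}, we start from the argument of Montiel--Ros \cite{MR}, which computes the volume of a set along its inner normal rays. The Jacobian of the normal map is bounded by a polynomial of degree $n-1$ in $H$, whereas the dissipation controls $H-\lambda$ only in $L^2$. This is the origin of the restriction $n\le3$ in Theorem \ref{thm JN}. In higher dimensions, the rays issuing from a tiny and very concave piece of boundary may fill a large volume.

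Our main observation is that this cannot happen often. A very concave piece of boundary moves quickly, so the distance to the boundary increases quickly on all of its rays. But the squared distance can only \emph{decrease} at a controlled rate. Hence each point of space lies on such a ray during a small fraction of the time. To use this observation we establish two properties of the scheme which hold for every norm:
\begin{itemize}
\item The set $E_k$ and its exterior are outward minimizing up to a forcing term, and this alone implies a sharp Steiner-type inequality (Proposition \ref{prop steiner}).
\item The perimeters satisfy a lower density bound, averaged in time, at all scales between $\sqrt h$ and $1$ (Proposition \ref{prop density}). This replaces the monotonicity formula, which is not available for anisotropic energies.
\end{itemize}

Section \ref{sec basic} collects the basic properties of the scheme, and Section \ref{sec steiner} proves the Steiner inequality. Section \ref{sec dist} studies the distance function in time. Theorem \ref{thm main} and the two corollaries are proved in Section \ref{sec conv}, and Theorem \ref{thm exp} in Section \ref{sec exp}.

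\section{Basic properties of the scheme and outward minimality}\label{sec basic}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$, $\phi$, $\psi$, $m$ and $P(E_0)$, and $h$ is smaller than such a constant. Balls $B_r(x)$ are Euclidean. We write $\mu_E$ for the measure $\phi(\nu)\Ha^{n-1}$ restricted to $\partial^*E$, and
\[
\mu_k=\mu_{E_k},\qquad v_k=\frac{sd_{E_{k-1}}}h,\qquad D_k=\int_{E_k\Delta E_{k-1}}|v_k| .
\]
Using $E_{k-1}$ as a competitor in \eqref{MM} gives
\begin{equation}\label{diss}
\En_k+D_k\le\En_{k-1}.
\end{equation}
In particular $P(E_k)\le C$, $\sum_kD_k\le C$ and $\big||E_k|-m\big|\le C\sqrt h$.

The following estimates go back to \cite{LS,MSS}. We recall the argument to make clear that it needs no regularity of the norms.

\begin{lem}\label{lem basic}
For $k\ge1$ the set $E_k$ has a bounded open representative, used from now on, with $|\partial E_k|=0$ and
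\begin{align}
&\min\{|B_r(x)\cap E_k|,|B_r(x)\setminus E_k|\}\ge cr^n&&\text{for }x\in\partial E_k,\ r\le\sqrt h,\label{dens}\\
&|v_k|\le Ch^{-1/2}&&\text{on }\partial E_k\text{ and a.e. on }E_k\Delta E_{k-1},\label{Linfty}\\
&h\int v_k^2\,d\mu_k\le CD_k,\label{L2}\\
&|E_k\Delta E_{k-1}|\le C\beta h+D_k/\beta&&\text{for }k\ge2,\ 0<\beta\le1.\label{L1}
\end{align}
\end{lem}

\begin{proof}
Suppose that $\rho=sd_{E_{k-1}}(x)>0$ and that $w(r)=|E_k\cap B_r(x)|$ is positive for all $r>0$. For a small constant $c_0$ we have $\rho/2\le sd_{E_{k-1}}\le2\rho$ on $B_{c_0\rho}(x)$. We compare $E_k$ with $E_k\setminus B_r(x)$ and use the isoperimetric inequality. For a.e.\ $r\le c_0\rho$ this gives
\[
cw^{\frac{n-1}n}+c\mu_k(B_r(x))+\Big(\frac\rho{2h}-\frac1{\sqrt h}\Big)w\le Cw'\le Cr^{n-1}.
\]
The third term is negative only if $\rho<2\sqrt h$, and then it is absorbed by the first if $c_0$ is small. Hence $w(r)\ge cr^n$. It follows that $\rho\le C\sqrt h$ and $\mu_k(B_r(x))\le Cr^{n-1}$. With $5r=c_0\rho$ we obtain
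\[
\int_{B_{5r}(x)}sd_{E_{k-1}}^2\,d\mu_k\le C\rho^{n+1}\le C\int_{B_r(x)\cap(E_k\Delta E_{k-1})}|sd_{E_{k-1}}| .
\]
Points with $sd_{E_{k-1}}(x)<0$ are treated by passing to complements. This proves \eqref{Linfty} on the support of $\mu_k$ and a.e.\ on $E_k\Delta E_{k-1}$. Vitali's covering lemma gives \eqref{L2}.

Consequently $P(E_k)\le P(F)+Ch^{-1/2}|F\Delta E_k|$ whenever $F\Delta E_k$ lies in a ball of radius $\sqrt h$ centered on the support of $\mu_k$. The usual comparison with $E_k\cup B_r(x)$ and $E_k\setminus B_r(x)$, cf.\ \cite[Chapter 21]{Ma}, gives \eqref{dens} on this support. Hence there is an open representative whose boundary is this support and is Lebesgue null.

Finally, \eqref{dens}, the relative isoperimetric inequality and a covering argument give $|\{|v_k|<\beta\}|\le C\beta h$ for $k\ge2$. Chebyshev's inequality then yields \eqref{L1}.
\end{proof}

We now add a forcing term to the notion of $\delta$-outward minimality of \cite{DL}. Call an open set $U$ \emph{regular} if $P(U)<\infty$, the boundary $\partial U$ is non-empty, compact and Lebesgue null, and $|B\setminus U|>0$ for every ball $B$ centered on $\partial U$. We write
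\[
d_U(x)=\min_{y\notin U}\phi^\circ(y-x).
\]

\begin{defn}\label{def H}
Let $U$ be regular and let $f$ be continuous on $\R^n$. We write $H_U\ge f$ if for every $\eta>0$ there is $\delta>0$ such that
\begin{equation}\label{outward}
P(U)+\int_{F\setminus U}(f-\eta)\le P(F)\qquad\text{for all $F$ with }U\subset F\subset U+B_\delta .
\end{equation}
\end{defn}

For non-smooth $\phi$ the perimeter is not differentiable along general deformations. It is differentiable along dilations, and this suffices to produce a Lagrange multiplier. In the next lemma the error terms are uniform among sets $F$ contained in any fixed ball.

\begin{lem}\label{lem mult}
Let $E$ be a bounded set of finite perimeter with $|E|>0$, let $g$ be Lipschitz, and let $J(F)=P(F)+\int_Fg$. Assume that $J(F)\ge J(E)-o(|F\Delta E|)$ whenever $|F|=|E|$. Define $\lambda$ by
\begin{equation}\label{def lambda}
n\lambda|E|=(n-1)P(E)+\int_E\diver(g(x)x)\,dx .
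\end{equation}
Then, without any constraint on the volume,
\begin{equation}\label{crit}
J(F)-\lambda|F|\ge J(E)-\lambda|E|-o(|F\Delta E|).
\end{equation}
\end{lem}

\begin{proof}
Let $\eps=|F\Delta E|$ and $s=(|E|/|F|)^{1/n}=1+O(\eps)$. Then $|sF|=|E|$ and $|sF\Delta E|=O(\eps)$, so
\[
P(F)+\int_Fs\,g(sx)\,dx=s^{1-n}J(sF)\ge s^{1-n}J(E)-o(\eps).
\]
Since $s\,g(sx)-g(x)=O(\eps)$ locally uniformly, dominated convergence gives
\[
\int_F\big(s\,g(sx)-g(x)\big)\,dx=(s-1)\int_E(g+x\cdot\nabla g)\,dx+o(\eps).
\]
Thus $J(F)\ge J(E)+(1-s)n\lambda|E|-o(\eps)$. It remains to note that $(1-s)n|E|=|F|-|E|+O(\eps^2)$.
\end{proof}

The lemma applies to $E=E_k$ with $g=v_k$, and we call the resulting multiplier $\lambda_k$. By Lemma \ref{lem basic}, both $U_k^+=E_k$ and $U_k^-=\R^n\setminus\overline{E_k}$ are regular.

\begin{lem}\label{lem EL}
For $k\ge1$ we have
\begin{equation}\label{Hk}
H_{U_k^\pm}\ge\pm(\lambda_k-v_k).
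\end{equation}
For every smooth vector field $X$, as $s\to0$,
\begin{equation}\label{first var}
P\big((\mathrm{id}+sX)(E_k)\big)\ge P(E_k)+s\int_{\partial^*E_k}(\lambda_k-v_k)X\cdot\nu\,d\Ha^{n-1}-o(|s|).
\end{equation}
Moreover,
\begin{equation}\label{lambda bound}
|\lambda_k|\le C\big(1+\sqrt{D_k/h}\big),
\end{equation}
and $|E_k|=m$ unless $D_k\ge c$.
\end{lem}

\begin{proof}
Since $|\partial E_k|=0$, the volume of the $\delta$-neighborhood of $\partial E_k$ vanishes with $\delta$. So \eqref{Hk} follows from \eqref{crit}, applied to supersets and to subsets of $E_k$. Inequality \eqref{first var} is also a special case of \eqref{crit}.

The relative isoperimetric inequality on a grid of cubes gives a point $x_0$ with $|E_k\cap B_1(x_0)|\ge c$. The field $X=(x-x_0)/\sqrt{1+|x-x_0|^2}$ is bounded in $C^1$ and has positive divergence, so $\int_{E_k}\diver X\ge c$. It changes the perimeter by at most $C|s|$. Using both signs of $s$ in \eqref{first var} we get $|\lambda_k|\le C+C\int|v_k|\,d\mu_k$, and \eqref{L2} gives \eqref{lambda bound}.

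If $|E_k|\ne m$, the functional in \eqref{MM} is differentiable along dilations of $E_k$. Then \eqref{def lambda} gives $|\lambda_k|=h^{-1/2}$, and \eqref{lambda bound} forces $D_k\ge c$.
\end{proof}

We will use outward minimality through the following consequence of the divergence theorem on $G\setminus U$. Suppose that $G\setminus U$ is bounded and that, near its closure, $\xi$ is a Lipschitz field with values in $W$ which satisfies $\xi\cdot\nu_G=\phi(\nu_G)$ on $\partial^*G$. Then
\begin{equation}\label{calib}
P(U\cup G)-P(U)\le\int_{G\setminus U}\diver\xi .
\end{equation}

\begin{lem}\label{lem touch}
Let $H_U\ge f$, $x\in U$ and $r=d_U(x)$. Then there is $y\in\partial U$ with $\phi^\circ(y-x)=r$ and $f(y)\le(n-1)/r$.
\end{lem}

\begin{proof}
Take $G=x+(r+s)W$ and $\xi=(\cdot-x)/\phi^\circ(\cdot-x)$. On $G\setminus U$ we have $\diver\xi\le(n-1)/r$ a.e. This set has positive measure, and it shrinks to the set of contact points as $s\downarrow0$. The claim follows from \eqref{outward} and \eqref{calib}.
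\end{proof}

\section{A Steiner inequality for outward minimizing sets}\label{sec steiner}

A \emph{ray} of a regular set $U$ is a triple $(y,\zeta,\ell)\in\partial U\times\partial W\times[0,\infty]$ such that
\[
d_U(y-r\zeta)=r\qquad\text{for }0\le r<\ell .
\]
The rays form a compact set. If $\phi$ is smooth and elliptic, a ray of positive length with foot $y\in\partial^*U$ has direction $\zeta=D\phi(\nu(y))$. For a general norm many rays may have the same foot. We therefore replace the normal map by a measure on the set of rays.

\begin{prop}\label{prop steiner}
Let $H_U\ge f$. There is a measure $\sigma$ on the rays of $U$, whose $y$-marginal is $\mu_U$, such that for every Borel function $g\ge0$
\begin{equation}\label{steiner}
\int_Ug\,dx\le\int\!\!\int_0^\ell g(y-r\zeta)\Big(1-\frac{rf(y)}{n-1}\Big)_+^{n-1}dr\,d\sigma(y,\zeta,\ell).
\end{equation}
\end{prop}

For $f>0$ and $g=1$ this gives the Heintze--Karcher inequality $|U|\le\frac{n-1}n\int f^{-1}\,d\mu_U$.

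\begin{proof}
In the first three steps we assume that $\phi^2$ is smooth with positive definite Hessian away from the origin. We consider a set $V$ of finite perimeter with compact boundary which satisfies \eqref{outward} with $\eta=0$ for some $\delta>0$.

Comparison with $V\cup B_r(y)$ gives a lower volume density bound for the complement of $V$. Hence $V$ agrees a.e.\ with the open set of points which have a neighborhood essentially contained in $V$. We use this representative. Its complement has positive lower density at every point of $\partial V$.

\medskip
\noindent\emph{Step 1: Touching from inside.} The $\phi$-curvatures of a smooth oriented hypersurface $S$ are the eigenvalues of the tangential derivative of $D\phi(\nu_S)$. Let $H_S$ be their sum. We claim that if $S$ passes through $y\in\partial V$, and $V$ contains the inner side of $S$ near $y$, then $H_S(y)\ge f(y)$.

Suppose not. In local coordinates centered at $y$, write the inner side as $\{x_n<u(x')\}$. Let $G=\{x_n<u(x')-\theta|x'|^2+s\}$, restricted to a small cylinder, with $0<s\ll\theta\ll1$. Then $G\setminus V$ has positive measure and lies in a small neighborhood of $y$. There the field $\xi=D\phi(\nu_G)$, extended independently of $x_n$, satisfies $\diver\xi<f$. By \eqref{calib} this contradicts outward minimality.

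\medskip
\noindent\emph{Step 2: The Jacobian.} The function $d=d_V$ is locally semiconcave in $V$. By Alexandrov's theorem there is a set $V'$ of full measure in $V$ at whose points $d$ has a second order expansion and $\nabla d$ has a first order expansion. For $x\in V'$ put
\[
r=d(x),\qquad p=-\nabla d(x),\qquad z(x)=D\phi(p).
\]
The unique $\phi^\circ$-nearest point of $\partial V$ is $y(x)=x+rz(x)$. The matrix $Dz=-D^2\phi(p)D^2d$ has range in $p^\perp$. Its restriction to $p^\perp$ is the product of a positive definite map and a symmetric one, so it has real eigenvalues $\kappa_1,\dots,\kappa_{n-1}$. Since $d\le\phi^\circ(y-\cdot)$ with equality at $x$, we have $1+r\kappa_i\ge0$.

Let $q$ be the quadratic polynomial which touches $d$ from below at $x$ and has Hessian $D^2d(x)-\eps I$. Near $x$, the hypersurface $S=\{q=r\}$ lies in $\{d\ge r\}$. Oriented by $-\nabla q$, it has $\phi$-curvatures $\kappa_i^\eps>\kappa_i$ at $x$. Therefore
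\[
(x',s)\longmapsto x'+sD\phi(\nu_S(x')),\qquad x'\in S,
\]
is a diffeomorphism near $(x,r)$, and it maps points with $s<r$ into $V$. The image of $\{s=r\}$ passes through $y$, where its $\phi$-curvatures are $\kappa_i^\eps/(1+r\kappa_i^\eps)$. By Step 1 their sum is at least $f(y)$. Each of them is at most $1/r$. Letting $\eps\downarrow0$ we conclude that $1+r\kappa_i>0$ and
\[
\sum_i\frac1{1+r\kappa_i}=n-1-r\sum_i\frac{\kappa_i}{1+r\kappa_i}\le n-1-rf(y).
\]
The inequality between the arithmetic and geometric means gives
\begin{equation}\label{jac}
\prod_i\frac1{1+r\kappa_i}\le\Big(1-\frac{rf(y)}{n-1}\Big)_+^{n-1}.
\end{equation}

\medskip
\noindent\emph{Step 3: The area formula.} Let $\Phi(x)=(y(x),d(x))$. The set $V'$ is a countable union of sets on which $\Phi$ is Lipschitz \cite[3.1.8]{Fe}. The differential of $\Phi$ sends $\tau\in p^\perp$ to $(\tau+rDz\,\tau,0)$, and it sends $z$ into $p^\perp\times\{-1\}$. Hence the $n$-dimensional Jacobian of $\Phi$ equals
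\[
\frac{\prod_i(1+r\kappa_i)}{\phi(p/|p|)}>0 .
\]
In particular, $\Ha^n$-null sets have Lebesgue null preimages.

At $y(x)$ the set $V$ has an interior tangent Wulff shape, and its complement has positive lower density. So $y(x)$ belongs to the essential boundary of $V$. By Federer's theorem \cite[Theorem 16.2]{Ma} and the preceding observation, $y(x)\in\partial^*V$ for a.e.\ $x$. For such $x$ we have $\nu_V(y)=p/|p|$, and thus $x=y-rD\phi(\nu_V(y))$. So $\Phi$ is injective on a set of full measure.

Let $\sigma$ be the image of $\mu_V$ under $y\mapsto(y,D\phi(\nu_V(y)),\ell(y))$, where $\ell(y)$ is the maximal length for which this triple is a ray. The area formula and \eqref{jac} now give \eqref{steiner} for $V$.

\medskip
\noindent\emph{Step 4: General norms.} Choose norms $\phi_i\to\phi$ which are smooth and elliptic as above, and denote their perimeters by $P_i$. Fix $\eta>0$ and take $\delta$ from Definition \ref{def H}. Let $V_i$ minimize
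\[
P_i(F)-\int_{F\setminus U}(f-2\eta)\qquad\text{among all $F$ with }U\subset F\subset U+B_\delta .
\]
Comparison with $U$ shows that $P_i(V_i)$ is bounded. Together with \eqref{outward} it gives
\[
P(U)+\eta|V_i\setminus U|\le P(V_i)-\int_{V_i\setminus U}(f-2\eta)\le P(U)+o(1).
\]
Thus $|V_i\setminus U|\to0$ and $P_i(V_i)\to P(U)$. By lower semicontinuity, the $\phi_i$-perimeter measures of $V_i$ converge weakly to $\mu_U$.

If a ball $B$ is disjoint from $U$, then $V_i\setminus B$ is a competitor. Hence, away from $\overline U$, the sets $V_i$ satisfy a lower volume density bound uniformly in $i$. It follows that $V_i\subset U+B_{\delta_i}$ with $\delta_i\to0$. This has two consequences. First, Steps 1--3 apply to $V_i$, $\phi_i$ and $f-2\eta$, and they produce measures $\sigma_i$. Second, since $U$ is regular, the $\phi_i^\circ$-distance to the complement of $V_i$ converges locally uniformly to $d_U$.

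A weak limit of the $\sigma_i$ is therefore concentrated on the rays of $U$ and has $y$-marginal $\mu_U$. For continuous $g$ with compact support, the inner integral in \eqref{steiner} is continuous in $(y,\zeta,\ell)$. So \eqref{steiner} passes to the limit, with $f-2\eta$ in place of $f$. We let $\eta\downarrow0$ by the same compactness argument. Since \eqref{steiner} is an inequality between Radon measures, it extends to Borel functions $g\ge0$.
\end{proof}

\section{The distance function for the implicit time discretization}\label{sec dist}

Let $d_k$ be the $\phi^\circ$-distance to $\partial E_k$. On $U_k^\pm$ it agrees with $d_{U_k^\pm}$. It can jump upwards from one step to the next, for instance when a hole closes. We show that it cannot decrease quickly, and deduce that the sets
\[
Z_k^L=\{x\in\R^n:\ d_k(x)^2-d_{k-1}(x)^2>Lh\},\qquad L\ge1,
\]
are rarely visited. A \emph{window} is a set of indices $I=\{k_0+1,\dots,k_1\}$ with $1\le k_0<k_1$, whose length $\tau=(k_1-k_0)h$ is at most $1$. By \eqref{diss} and \eqref{lambda bound},
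\begin{equation}\label{lambda sum}
\sum_{k\in I}h|\lambda_k|\le C\sqrt\tau .
\end{equation}

\begin{lem}\label{lem time}
For every window and every $x\in\R^n$,
\begin{align}
d_{k_0}(x)&\le d_{k_1}(x)+C\sqrt\tau,\label{persist}\\
h\,\#\{k\in I:\ x\in Z_k^L\}&\le\frac CL\big(d_{k_1}(x)^2+\tau\big).\label{rare}
\end{align}
Moreover, if $x\in U_{k_0}^\pm$ and $d_{k_0}(x)>C\sqrt\tau$, then $x\in U_{k_1}^\pm$.
\end{lem}

\begin{proof}
We omit the argument $x$. We first show that for $k\ge2$
\begin{equation}\label{one step}
d_{k-1}^2-d_k^2\le Ch\big(1+|\lambda_k|d_k\big).
\end{equation}
We may assume that $d_{k-1}>d_k$ and that $d_{k-1}\ge C_1\sqrt h$ for a large constant $C_1$. Let $x\in U_{k-1}^\pm$. By \eqref{Linfty}, $x$ lies in $U_k^\pm$, with the same sign, and $d_k\ge d_{k-1}/2$.

By \eqref{Hk} and Lemma \ref{lem touch} there is $y$ with $\phi^\circ(y-x)=d_k$ and $\pm(\lambda_k-v_k(y))\le(n-1)/d_k$. This point lies in $U_{k-1}^\pm$, at $\phi^\circ$-distance at least $d_{k-1}-d_k$ from its boundary. Hence
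\[
c\,\frac{d_{k-1}-d_k}h\le\mp v_k(y)\le\frac{n-1}{d_k}+|\lambda_k| .
\]
Multiplying by $d_{k-1}+d_k\le3d_k$ gives \eqref{one step}.

Let $M=\max_{k_0\le k\le k_1}d_k$. By \eqref{lambda sum} and \eqref{one step},
\[
\sum_{k\in I}(d_{k-1}^2-d_k^2)_+\le C(\tau+M\sqrt\tau).
\]
In particular $M^2\le d_{k_1}^2+C(\tau+M\sqrt\tau)$, so $M\le d_{k_1}+C\sqrt\tau$. This proves \eqref{persist}. It also gives
\[
\sum_{k\in I}(d_k^2-d_{k-1}^2)_+\le d_{k_1}^2+\sum_{k\in I}(d_{k-1}^2-d_k^2)_+\le C(d_{k_1}^2+\tau),
\]
and \eqref{rare} follows. For the last assertion, \eqref{persist} shows that $d_k\ge C_1\sqrt h$ throughout the window. By \eqref{Linfty}, $x$ then never changes sides.
\end{proof}

\begin{rem}\label{rem exist}
By \eqref{Linfty} and \eqref{persist}, the sets $E_h(t)$ stay in a fixed ball for $t$ in a bounded interval. Together with the perimeter bound and \eqref{L1}, this gives the compactness needed for the existence of flat flows, for all norms $\phi$ and $\psi$.
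\end{rem}

Outside $Z_k^L$, the contribution of $v_k$ to the Jacobian in \eqref{steiner} is bounded.

\begin{lem}\label{lem shadow}
Let $k\ge2$ and let $(y,\zeta,\ell)$ be a ray of $U_k^\pm$. If $0<r<\ell$ and $x=y-r\zeta\notin Z_k^L$, then $\pm r\,v_k(y)\le CL$.
\end{lem}

\begin{proof}
We may assume that $w=\pm v_k(y)$ is positive. Then $y\in U_{k-1}^\mp$ and $d_{k-1}(y)\ge chw$.

If $x\in U_{k-1}^\pm$, the segment from $x$ to $y$ crosses $\partial E_{k-1}$. Hence $0\le d_{k-1}(x)\le r-chw$, and
\[
Lh\ge r^2-d_{k-1}(x)^2\ge c\,rhw .
\]
If $x\notin U_{k-1}^\pm$, then $d_{k-1}(x)\le C\sqrt h$ by \eqref{Linfty}. Thus $r^2\le(L+C)h$, and \eqref{Linfty} gives $rw\le C\sqrt L$.
\end{proof}

The first application is the density bound.

\begin{prop}\label{prop density}
Let $I$ be a window, let $r=\sqrt\tau$, and let $x_0\in\partial E_{k_1}$. Then
\[
\mu_k\big(B_{Cr}(x_0)\big)\ge cr^{n-1}\qquad\text{for at least half of the indices }k\in I .
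\]
In particular, $\partial E_{k_1}$ can be covered by $Cr^{1-n}$ balls of radius $Cr$.
\end{prop}

\begin{proof}
Let $B=B_r(x_0)$. By \eqref{persist}, $d_k\le Cr$ on $B$ for all $k\in I$. By \eqref{rare} and \eqref{lambda sum}, the fraction of indices $k\in I$ for which $|Z_k^L\cap B|>|B|/2$ or $r|\lambda_k|>L$ is at most $C/L$. Fix $L$ so that this fraction is at most $1/2$.

For each of the other indices, apply Proposition \ref{prop steiner} to $U_k^+$ and to $U_k^-$, with $f=\pm(\lambda_k-v_k)$ and $g=\chi_{B\setminus Z_k^L}$. Only rays with $y\in B_{Cr}(x_0)$ contribute, and only up to length $Cr$. By Lemma \ref{lem shadow}, the Jacobian factor is bounded wherever $g\ne0$. Hence $|B|/2\le Cr\,\mu_k(B_{Cr}(x_0))$.

For the last assertion, average over $k\in I$ and sum over a maximal disjoint family of balls $B_{Cr}(x_0)$ centered on $\partial E_{k_1}$. The bound $P(E_k)\le C$ limits their number.
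\end{proof}

The components of $E_k$ may drift far apart. Proposition \ref{prop density} lets us dilate them about separate centers, and this identifies the multiplier.

\begin{cor}\label{cor lambda}
If $kh\ge2$, then $\overline{E_k}$ is contained in at most $C$ disjoint closed balls of radius at most $C$, and
\begin{equation}\label{pohozaev}
\big|n\lambda_k|E_k|-(n-1)P(E_k)\big|\le C\int|v_k|\,d\mu_k .
\end{equation}
\end{cor}

\begin{proof}
Cover $\partial E_k$ using Proposition \ref{prop density} with $\tau\in[1/2,1]$. As long as two of the closed balls meet, replace them by a single ball containing both. This ends with disjoint balls of bounded radius. The complement of their union is connected and unbounded, so it does not meet $E_k$.

Let $x_i$ be the centers, and let $X$ be a smooth field equal to $x-x_i$ near the $i$-th ball. The left-hand side of \eqref{first var} is then $(1+s)^{n-1}P(E_k)$. Using both signs of $s$ gives \eqref{pohozaev}.
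\end{proof}

\section{Convergence to Wulff shapes and proof of Theorem \ref{thm main}}\label{sec conv}

We first analyze near equality in the Heintze--Karcher inequality. The counting of the deepest points is in the spirit of \cite{JN}.

\begin{lem}\label{lem rigid}
Let $R>0$, and let $U_j$ be bounded regular sets with $|U_j|\to m$ and $P(U_j)\to nm/R$. Let $\sigma_j$ be measures on their rays with $y$-marginals $\mu_{U_j}$. Assume that
\begin{equation}\label{almost}
\int_{U_j}g\,dx\le\int\!\!\int_0^\ell g(y-r\zeta)\Big(1-\frac rR\Big)_+^{n-1}dr\,d\sigma_j+o(1),
\end{equation}
uniformly among Borel functions $0\le g\le1$. Then $N=m/|RW|$ is an integer. Moreover, there are $\eps_j\to0$ and, for large $j$, points $x_1,\dots,x_N\in U_j$ such that
\[
d_{U_j}(x_i)\ge R-\eps_j,\qquad\phi^\circ(x_i-x_l)\ge2R-\eps_j\quad\text{for }i\ne l,
\]
and
\begin{equation}\label{conc}
\mu_{U_j}\Big(\R^n\setminus\bigcup_i\big(x_i+(R+\eps_j)W\big)\Big)\to0 .
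\end{equation}
\end{lem}

\begin{proof}
Taking $g=1$ we find
\[
m\le\frac Rn\int\Big(1-\Big(1-\frac\ell R\Big)_+^n\Big)\,d\sigma_j+o(1).
\]
The total mass of $\sigma_j$ tends to $nm/R$, so $\int(1-\ell/R)_+^n\,d\sigma_j\to0$. Choose $\theta_j\downarrow0$ such that $\sigma_j(\{\ell\le R-\theta_j\})\to0$, and let $K_j=\{d_{U_j}\ge R-\theta_j\}$.

A ray with $\ell>R-\theta_j$ meets $K_j$, and all its points with $0\le r\le R$ lie in $K_j+RW$. By \eqref{almost} and the condition on the marginal,
\begin{equation}\label{cover}
|U_j\setminus(K_j+RW)|\to0,\qquad\mu_{U_j}\big(\R^n\setminus(K_j+RW)\big)\to0 .
\end{equation}
Another application of \eqref{almost} gives, uniformly in $s\in(0,R)$,
\begin{equation}\label{deep}
|\{d_{U_j}>R-s\}|\le m(s/R)^n+o(1).
\end{equation}
Let $s_j\downarrow0$ so slowly that $\theta_j=o(s_j)$ and the error in \eqref{deep} is $o(s_j^n)$. Let $x_1,\dots,x_{N_j}$ be a maximal subset of $K_j$ with mutual $\phi^\circ$-distances at least $2s_j$. The interiors of the sets $x_i+(s_j-\theta_j)W$ are disjoint and lie in $\{d_{U_j}>R-s_j\}$. Hence $N_j|RW|\le m+o(1)$.

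On the other hand, maximality and \eqref{cover} give
\[
m-o(1)\le\Big|\bigcup_i\big(x_i+(R+2s_j)W\big)\Big|\le N_j|RW|+o(1).
\]
So $N_j=m/|RW|$ for large $j$, and the pairwise overlaps in this union have vanishing volume. The latter means that $\phi^\circ(x_i-x_l)\ge2R-o(1)$ for $i\ne l$. Finally, \eqref{conc} follows from \eqref{cover}.
\end{proof}

The next proposition is the discrete form of the main theorem.

\begin{prop}\label{prop discrete}
Let $h_j\downarrow0$ and $t_j\ge4$. Assume that $\En_{h_j}(t_j-2)$ and $\En_{h_j}(t_j)$ converge to the same number $P_\infty$, and put $R=nm/P_\infty$. Then $N=m/|RW|$ is an integer. For every $\eps\in(0,R)$ and all large $j$, the set $E_{h_j}(t_j)$ satisfies \eqref{close} for suitable centers, with a disjoint union on the left.
\end{prop}

\begin{proof}
The isoperimetric inequality gives $P_\infty>0$. We suppress the index $j$. Let $I$ be the window with $k_1=\lfloor t/h\rfloor$ and $k_0=k_1-\lfloor1/h\rfloor$.

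\medskip
\noindent\emph{Step 1: Most time steps are good.} By \eqref{diss}, $\sum_{k\in I}D_k\to0$. Lemma \ref{lem EL} then gives $|E_k|=m$ for $k\in I$, and so $P(E_k)\to P_\infty$ uniformly in $k\in I$. By \eqref{L2} we can let $L=L_j\to\infty$ so slowly that
\[
L^{n-1}\sum_{k\in I}h\int|v_k|\,d\mu_k\to0 .
\]
We claim that
\begin{equation}\label{bad small}
\sum_{k\in I}h\,|Z_k^L\cap E_k|\le C/L .
\end{equation}
The volume bound gives $d_k\le C$ on $E_k$. Let $x\in A=\bigcup_{k\in I}E_k$, and apply Lemma \ref{lem time} to the part of $I$ which ends at the last index $k$ with $x\in E_k$. We obtain
\[
h\,\#\{k\in I:\ x\in Z_k^L\cap E_k\}\le C/L\qquad\text{and}\qquad d_{k_0}(x)\le C .
\]
The second bound and Corollary \ref{cor lambda} give $|A|\le C$. Integrating the first bound over $A$ proves \eqref{bad small}.

By Chebyshev's inequality there are $\gamma_j\to0$ such that
\begin{equation}\label{good}
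|Z_k^L\cap E_k|+L^{n-1}\int|v_k|\,d\mu_k\le\gamma_j
\end{equation}
for all $k\in I$ with at most $\gamma_j/h$ exceptions. We call the indices satisfying \eqref{good} \emph{good}.

\medskip
\noindent\emph{Step 2: The sets at good steps.} Consider any sequence of good indices $k$. By \eqref{pohozaev}, $\lambda_k\to(n-1)/R$. The rays of $E_k$ have bounded length. If $0<r<\ell$ and $y-r\zeta\notin Z_k^L$, then Lemma \ref{lem shadow} and the mean value theorem give
\[
\Big(1-\frac{r(\lambda_k-v_k(y))}{n-1}\Big)_+^{n-1}\le\Big(1-\frac rR\Big)_+^{n-1}+CL^{n-2}|v_k(y)|+o(1).
\]
Given $0\le g\le1$, apply Proposition \ref{prop steiner} to $E_k$ and the function $g\chi_{E_k\setminus Z_k^L}$. In view of \eqref{good}, we obtain \eqref{almost}. So Lemma \ref{lem rigid} applies along every sequence of good indices. In particular $N$ is an integer.

\medskip
\noindent\emph{Step 3: The inner inclusion.} Choose good indices $k$ with $(k_1-k)h\to0$, and let $x_1,\dots,x_N$ be the points given by Lemma \ref{lem rigid}. By Lemma \ref{lem time}, $x_i\in E_{k_1}$ and $d_{k_1}(x_i)\ge R-o(1)$. This proves the first inclusion in \eqref{close} and the disjointness. Since $|E_{k_1}|=m=N|RW|$, we also get
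\begin{equation}\label{no room}
\Big|E_{k_1}\setminus\bigcup_i(x_i+RW)\Big|\to0 .
\end{equation}

\medskip
\noindent\emph{Step 4: The outer inclusion.} Suppose that along a subsequence there are points $x_0\in\partial E_{k_1}$ with $\phi^\circ(x_0-x_i)\ge R+\eps/2$ for all $i$. Fix a small $r>0$. By Proposition \ref{prop density} and Step 1, there are good indices $k'$ with
\[
(k_1-k')h\le r^2\qquad\text{and}\qquad\mu_{k'}(B_{Cr}(x_0))\ge cr^{n-1}.
\]
By \eqref{conc}, one of the points $x'$ which Lemma \ref{lem rigid} associates with $E_{k'}$ satisfies $\phi^\circ(x_0-x')\le R+Cr+o(1)$. By Lemma \ref{lem time},
\[
x'+(R-Cr-o(1))W\subset E_{k_1}.
\]
This Wulff shape comes within distance $Cr+o(1)$ of $x_0$. If $r$ is small compared with $\eps$, it has volume at least $c\eps^n$ outside $\bigcup_i(x_i+RW)$. This contradicts \eqref{no room}.

Hence $\partial E_{k_1}\subset\bigcup_i(x_i+(R+\eps/2)W)$ for large $j$. A point $x\in E_{k_1}$ outside $\bigcup_i(x_i+(R+\eps)W)$ would then satisfy $x+\frac\eps4W\subset E_{k_1}$, which again contradicts \eqref{no room}.
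\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The function $\En(t)$ decreases to a limit $P_\infty>0$. Let $R=nm/P_\infty$. Proposition \ref{prop discrete}, applied along a diagonal sequence, shows that $N=m/|RW|$ is an integer. We claim:
\begin{itemize}
\item[$(*)$] For every $\eps\in(0,R)$ there is $T$ such that, for every $T'>T$ and all $j$ large depending on $T'$, the sets $E_{h_j}(t)$ with $t\in[T,T']$ satisfy \eqref{close}, with a disjoint union on the left.
\end{itemize}
Suppose not. Then for every integer $T\ge4$ there is $T'>T$ such that the assertion fails at some $t\in[T,T']$ for infinitely many $j$. Choose one such $j\ge T$ with
\[
\En_{h_j}(T-2)\le\En(T-2)+1/T\qquad\text{and}\qquad\En_{h_j}(T')\ge P_\infty-1/T .
\]
Letting $T\to\infty$ contradicts Proposition \ref{prop discrete}.

Now fix $t\ge T$. Since $E_{h_j}(t)$ converges in $L^1$, the centers in $(*)$ stay bounded as $j\to\infty$. Passing to a subsequential limit gives \eqref{close} for $E(t)$, after an arbitrarily small increase of $\eps$.

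Finally, $\En(t-1)-\En(t)\to0$ as $t\to\infty$. By \eqref{diss} and Lemma \ref{lem EL}, for large $t$ we have $|E_{h_j}(t)|=m$ once $j$ is large. Hence $\lim_jP(E_{h_j}(t))=\En(t)$ for large $t$. Since $P(W)=n|W|$, we have $P_\infty=nm/R=N\,P(RW)$, which proves \eqref{energy limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor hidden}]
By lower semicontinuity, $P(E(t))\le\En(t)$. Consider a sequence of times tending to infinity, with centers for which \eqref{close} holds with $\eps\to0$. Pass to a subsequence along which each difference $x_i(t)-x_l(t)$ converges or tends to infinity. This splits the centers into groups.

After a translation adapted to one group, $E(t)$ converges in $L^1_{\rm loc}$ to a union of translates of $RW$ with disjoint interiors, one for each center in the group. Under our hypothesis two of them meet in at most one point, so their perimeters add up. Lower semicontinuity, summed over the groups, gives $\liminf P(E(t))\ge N\,P(RW)$. We conclude by \eqref{energy limit}.
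\end{proof}

\begin{proof}[Proof of Corollary \ref{cor alex}]
Let $m=|E|$ and $R=nm/P(E)$. Lemma \ref{lem mult} with $g=0$ gives \eqref{crit} with $\lambda=(n-1)/R$. Thus $P(E)\le P(F)+(\lambda+1)|F\Delta E|$ for perturbations in small balls. The resulting density estimates show that $E$ has a regular representative, and \eqref{crit} gives $H_E\ge\lambda$. By Proposition \ref{prop steiner}, Lemma \ref{lem rigid} applies to the constant sequence $U_j=E$. In the limit, $E$ contains the interiors of $N$ non-overlapping translates of $RW$, and these exhaust its volume.
\end{proof}

\section{Exponential convergence and proof of Theorem \ref{thm exp}}\label{sec exp}

In this section $\phi$ and $\psi$ are Euclidean. Then \eqref{first var} says that $\partial^*E_k$ has generalized mean curvature $\lambda_k-v_k$. As in \cite{JMPS,JMOS}, we derive exponential convergence from a quantitative Alexandrov inequality. Thanks to $(*)$, we need it only for sets which are uniformly close to a ball. For such sets Allard's Lipschitz approximation \cite{Al} can be carried out in every dimension with only $L^2$ control of the curvature.

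\begin{lem}\label{lem alex}
There are $\eps,C>0$, depending only on $n$, with the following property. Let $E$ be a set of finite perimeter with $|E|=|B_1|$, $B_{1-\eps}\subset E\subset B_{1+\eps}$ and $P(E)\le P(B_1)+\eps$. Let $\mu=\mu_E$, and assume that $\lambda\in\R$ and $v\in L^2(\mu)$ satisfy
\begin{equation}\label{EL}
\int(\diver X-\nu\cdot DX\,\nu)\,d\mu=\int(\lambda-v)X\cdot\nu\,d\mu\qquad\text{for all smooth }X .
\end{equation}
Then $P(E)-P(B_1)\le C\int v^2\,d\mu$.
\end{lem}

\begin{proof}
Let $e=P(E)-P(B_1)$. Testing \eqref{EL} with $X=x$ gives $|\lambda-(n-1)|\le C(e+\|v\|_{L^2})$. So we can write $\lambda-v=n-1-w$, where $b=\|w\|_{L^2(\mu)}\le C(e+\|v\|_{L^2})$. Since $e$ is small, it suffices to prove $e\le Cb^2$.

Suppose instead that $e>0$ and $b^2=o(e)$ along a sequence of sets with $\eps\to0$. The measures $\mu$ converge to the surface measure of the unit sphere $S$. After a translation of size $o(1)$, the origin minimizes $p\mapsto\int(|x-p|-1)^2\,d\mu$. Put
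\[
\varrho=|x|,\quad\omega=\frac x{|x|},\quad q=1-(\omega\cdot\nu)^2,\quad a^2=\int(\varrho-1)^2\,d\mu,\quad Q=\int(1-\omega\cdot\nu)\,d\mu .
\]
The choice of the origin gives
\begin{equation}\label{center}
\int(\varrho-1)\,\omega\,d\mu=0 .
\end{equation}

\medskip
\noindent\emph{Step 1: A Caccioppoli inequality.} We have $Q=P(E)-\int_E(n-1)/\varrho$. Among sets of volume $|B_1|$, the last integral is largest for $B_1$, where it equals $P(B_1)$. Hence $e\le Q$. Testing \eqref{EL} with $X=(\varrho-1)\omega$ gives
\[
\int\frac q\varrho\,d\mu=(n-1)\int(\varrho-1)\Big(\omega\cdot\nu-1+\frac{\varrho-1}\varrho\Big)d\mu-\int w(\varrho-1)\,\omega\cdot\nu\,d\mu .
\]
Therefore
\begin{equation}\label{cacc}
\int q\,d\mu\le C(a^2+b^2)+o(Q).
\end{equation}

\medskip
\noindent\emph{Step 2: Lipschitz approximation.} For $\gamma\in(0,1)$, let $G$ be the set of points $x\in\partial^*E$ such that
\[
\int_{B_r(x)}(q+w^2)\,d\mu\le\gamma\,\mu(B_r(x))\qquad\text{for all }r>0 .
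\]
By the Besicovitch covering theorem, $\mu(\R^n\setminus G)\le C\gamma^{-1}(\int q\,d\mu+b^2)$. We claim that, for a small fixed $\gamma$ and far enough along the sequence,
\begin{equation}\label{lip}
\big||x|-|x'|\big|\le\tfrac12|x-x'|\qquad\text{for all }x,x'\in G .
\end{equation}

For $x\in G$ we have $\int_{B_r(x)}|\lambda-v|\,d\mu\le n\,\mu(B_r(x))$ for all $r$. Let $\Theta(x,r)$ be $\mu(B_r(x))$ divided by the area of a flat $(n-1)$-dimensional disk of radius $r$. By the monotonicity formula \cite[5.1]{Al}, $e^{nr}\Theta(x,r)$ is non-decreasing in $r$. It tends to $1$ as $r\downarrow0$. By the convergence of $\mu$, it is at most $3/2$ at a small fixed radius.

Suppose that \eqref{lip} fails for $\gamma\to0$ along a subsequence. Then $|x-x'|\to0$, and we blow up at $x$ at the scale $|x-x'|$. A limit varifold is stationary, and all its planes are orthogonal to one vector $\omega_0$. Its weight is therefore invariant under translations in $\omega_0^\perp$. Its density ratios are at least $1$ at two points of different heights, so they are asymptotically at least $2$ at large radii. This contradicts the bound $3/2$ and proves \eqref{lip}.

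Thus $G$ lies in a radial graph $\varrho=1+u(\omega)$, where $u$ is Lipschitz on $S$ with $|\nabla u|\le C$ and $\sup|u|=o(1)$. Let $A\subset S$ be the radial projection of $\partial^*E\setminus G$. Both $\Ha^{n-1}(A)$ and the $\mu$-measure of the cone over $A$ are at most $C\mu(\R^n\setminus G)$. By slicing, for a.e.\ $\omega\notin A$ the half-line through $\omega$ meets $\partial^*E$ exactly once, on the graph, and there $\omega\cdot\nu>0$. At such points $1-\omega\cdot\nu\le q$. Hence $Q\le C(\int q\,d\mu+b^2)$. Together with \eqref{cacc}, this gives
\begin{equation}\label{all}
e\le Q\le C(a^2+b^2),\qquad\int q\,d\mu+\mu(\R^n\setminus G)\le C(a^2+b^2).
\end{equation}

\medskip
\noindent\emph{Step 3: Linearization.} By \eqref{all} and our assumption, $a>0$ and $b=o(a)$. On the graph, $\nu$ is parallel to $\omega-\nabla u/\varrho$, so $|\nabla u|^2\le Cq$ a.e.\ outside $A$. The area element of the graph is $1+O(|u|+|\nabla u|^2)$. Using \eqref{all} and $\sup|u|=o(1)$, we find
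\[
\int_S|\nabla u|^2\le Ca^2,\qquad\int_Su^2=a^2+o(a^2).
\]
Along a subsequence, $u/a$ converges weakly in $H^1(S)$ and strongly in $L^2(S)$ to a function $\bar u\ne0$.

Now test \eqref{EL} with $X=\chi(\omega)\omega$, where $\chi\in C^\infty(S)$. By \eqref{all},
\[
\int\frac{(n-1)(1-\varrho)\chi-(\omega\cdot\nu)(\nu\cdot\nabla\chi)}\varrho\,d\mu=O(a^2+b).
\]
The left-hand side equals $\int_S(\nabla u\cdot\nabla\chi-(n-1)u\chi)+O(a^2)$. Hence $-\Delta_S\bar u=(n-1)\bar u$, so $\bar u$ is the restriction of a linear function. But \eqref{center} gives $\int_S\bar u\,\omega=0$. Thus $\bar u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm exp}]
Constants may now depend on the flow. There is $g>0$ such that, at arbitrarily large times $T$, the centers $x_i(T)$ have mutual distances at least $2R+2g$. This condition is void if $N=1$. We fix a small $\theta>0$, then a small $\eps>0$, and then such a time $T$, large enough for $(*)$ and for $\En(T-1)-P_\infty$ to be small.

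Let $T'>T$, let $h=h_j$ with $j$ large, and let $k_0=\lfloor T/h\rfloor$. Let $k_1$ be the first index after $k_0$ with $|E_{k_1}\Delta E_{k_0}|>\theta$ or $k_1h\ge T'$. For $k_0\le k<k_1$, the set $E_k$ has volume $m$ and satisfies \eqref{close}. It is also within $L^1$-distance $2\theta$ of $E(T)$. Since $\theta$ and $\eps$ are small, its centers have mutual distances at least $2R+g$.

So $E_k$ splits into $N$ separated pieces $E^i$. Define $r_i\in[R-\eps,R+\eps]$ by $|B_{r_i}|=|E^i|$. Since $P(E_k)$ is close to $N\,P(B_R)$, the isoperimetric inequality shows that each $P(E^i)$ is close to $P(B_{r_i})$. After scaling, Lemma \ref{lem alex} applies to every piece. By concavity, $\sum_iP(B_{r_i})\le N\,P(B_R)=P_\infty$. With \eqref{L2} and \eqref{diss} we obtain
\[
\En_k-P_\infty\le C\int v_k^2\,d\mu_k\le\frac Ch(\En_{k-1}-\En_k).
\]
Iterating,
\begin{equation}\label{decay}
\En_k-P_\infty\le(\En_{k_0}-P_\infty)_+\,e^{-c(k-k_0)h}\qquad\text{for }k_0\le k<k_1 .
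\end{equation}

We also have $\En_{k_1}\ge P_\infty-o(1)$ as $j\to\infty$. By \eqref{diss} and \eqref{decay}, the sums of the $D_k$ over consecutive time intervals of unit length decay geometrically, up to errors $o(1)$. Sum \eqref{L1} over these intervals, optimizing $\beta$ on each. For $k_0\le l<k_1$ this gives
\begin{equation}\label{cauchy}
\sum_{k=l+1}^{k_1}|E_k\Delta E_{k-1}|\le C\sqrt{\En(T)-P_\infty}\;e^{-c(l-k_0)h}+o(1),
\end{equation}
where $c$ and $C$ do not depend on $T$ or $T'$. If $T$ was chosen large, the right-hand side is less than $\theta$. Hence $k_1h\ge T'$.

We let $j\to\infty$ and then $T'\to\infty$. By \eqref{cauchy}, $E(t)$ converges exponentially in $L^1$ to a set $F$. By \eqref{close}, $F$ is a union of $N$ balls of radius $R$, and their centers have mutual distances at least $2R+g$. By \eqref{decay}, $\En(t)\le P_\infty+Ce^{-ct}$. Finally, the volume of each of the $N$ pieces of $E(t)$ converges exponentially to $|B_R|$. The isoperimetric inequality therefore gives $P_\infty-Ce^{-ct}\le P(E(t))\le\En(t)$, which completes the proof.
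\end{proof}

\end{document}
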